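\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bT}{\mathbb T}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\cX}{\mathcal X}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}
\newcommand{\jv}[1]{\langle #1\rangle}\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Sym}{Sym}

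\begin{document}
\title{Derivation of the Boltzmann Equation for the Dynamics\\ of a Dilute Bose Gas in a Waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in a periodic tube of length $L$ and cross-sectional area $N$. They interact through a fixed repulsive potential of finite range, which may be arbitrarily strong and may have a hard core. The Hamiltonian also contains a static magnetic field of order $L^{-7/4}$, which does not appear in the limit. We prove that, as $L\to\infty$ and then $N\to\infty$, the reduced density matrices at times of order $L$ factorize, and the one-particle phase space distribution solves the nonlinear Boltzmann equation. The cross section is given by the exact two-body scattering amplitude. The convergence holds on every time interval on which the Boltzmann equation has a solution with a Gaussian upper bound. The gas need not be close to equilibrium or to vacuum. For bounded potentials and spatially homogeneous data the convergence holds for all times.
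\end{abstract}

\section{Introduction}

A dilute quantum gas should be governed by the two-body scattering problem. If the energy per particle is as small as the density, only scattering at zero energy matters. Erd\H os, Schlein and Yau \cite{ESY} proved that a condensate then follows the Gross-Pitaevskii equation, a reversible equation which depends on the potential through its scattering length. They also observed that energy stored at short wave lengths is not accounted for by this equation. If all particles have wave lengths comparable to the range of the potential, one expects an irreversible law instead: the Boltzmann equation, with the full scattering amplitude in place of the scattering length. This conjecture is formulated, for instance, in \cite{ESaY}.

In classical mechanics the corresponding problem is solved. Lanford \cite{La} treated a fraction of the mean free time. Deng, Hani and Ma \cite{DHM} reached the whole lifespan of a regular solution for hard spheres, and their theorem has been extended to short range potentials \cite{DJW,OA}.

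In quantum mechanics, the linear Boltzmann equation has been derived for one particle in a random medium \cite{EY,EE,Mi}. For the interacting gas at low density, Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP1} proved that a subseries of the Duhamel expansion converges to the Boltzmann solution, for short times and small potentials. At weak coupling they obtained convergence term by term \cite{BCEP2}. Chen and Holmer \cite{CH} derived the weak coupling equation under an assumed regularity bound on the many-body solution. For related results on Bose and Fermi gases see \cite{CHo,MNST}. We know of no published unconditional derivation of the nonlinear equation at low density.

In this paper we give such a derivation for a gas in a long tube. We let the density tend to zero first, and the width of the tube tend to infinity afterwards. The potential is neither small nor rescaled, and hard spheres are allowed. As in \cite{DHM}, the convergence lasts as long as the Boltzmann solution obeys a Gaussian bound.

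The theorem does not cover the usual Boltzmann-Grad limit in $\bR^3$, where the gas is as wide as its mean free path. In our order of limits the solution depends on one space variable and three velocity variables, and we obtain no rate. We also need a vanishingly weak magnetic field. The evolution is nevertheless unitary, and the Hamiltonian is explicit, deterministic and independent of time.

\section{The Main Results}

Let $\bT_L=\bR/L\bZ$ and $\bT=\bT_1$. The particles move in the tube $\Omega=\bT_L\times\bT_w^2$, and we write $x=(x^1,x^\perp)$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{j=1}^N\tfrac12\big(-i\nabla_j-A(x_j)\big)^2+\sum_{i<j}V(x_i-x_j),\qquad
A(x)=L^{-3/4}\cos(2\pi x^1/L)\,{\bf e},
\end{equation}
with ${\bf e}=(0,1,\sqrt2)$. We assume that $V\ge0$ is radial and vanishes for $|x|>R$. For some $R_0\in[0,R]$, it equals $+\infty$ for $|x|<R_0$ and is bounded and measurable for $|x|\ge R_0$. A hard core means a Dirichlet condition, and wave functions are extended by zero. We always take $w\ge 4R+20$. In the main theorem $w^2=N$, so that the density is $1/L$ and the mean free path is of order $L$.

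The relative motion of two particles in $\bR^3$ is governed by $-\Delta+V$. Its scattering solutions behave as $e^{ik\cdot r}+{\sf a}(k,k')e^{i|k||r|}/|r|$ for large $|r|$, where $k'=|k|r/|r|$. For bosons the relevant amplitude is ${\sf a}_s(k,k')={\sf a}(k,k')+{\sf a}(-k,k')$. The Boltzmann equation for $f_t(q,v)$, $(q,v)\in\bT\times\bR^3$, is
\begin{equation}\label{eq:B}
\partial_tf+v^1\partial_qf=Q(f,f),\qquad
Q(f,f)=\int_{\bR^3}dv_*\int_{S^2}d\omega\;|k|\,\big|{\sf a}_s(k,|k|\omega)\big|^2\,(f'f'_*-ff_*).
\end{equation}
Here $k=(v-v_*)/2$, and $f',f_*'$ are evaluated at $(v+v_*)/2\pm|k|\omega$. By a solution we mean a function which satisfies \eqref{eq:B} in integral form along almost every characteristic.

The one-particle phase space of the tube is $\cX=\bT\times\bR\times(2\pi/w)\bZ^2$, with points $z=(q,v)$. It carries the measure $dz=dq\,dv$, where $dv$ is $dv^1$ times $(2\pi/w)^2$ times the counting measure. We identify functions on $\cX$ with functions on $\bT\times\bR^3$ which are constant in $v^\perp$ on the squares of side $2\pi/w$ centered at the lattice points. We write $f^w$ for the average of $f$ over these squares.

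Fix $b\in C_0^\infty(\bR)$ with $\|b\|_2=1$, and define
\[
\phi_z(x)=\frac{\sqrt{2\pi}}{wL^{3/4}}\sum_{\xi\in2\pi\bZ/L}b\big(\sqrt L(\xi-v^1)\big)\,e^{i\xi(x^1-Lq)+iv^\perp\cdot x^\perp},
\qquad \gamma=\int_\cX f_0^w(z)\,|\phi_z\rangle\langle\phi_z|\,dz .
\]
If $f_0$ does not depend on $q$, then $\gamma$ is a function of the momentum. Let $\Pi$ be the projection onto the symmetric wave functions which vanish when two hard cores overlap. The initial state and its evolution are
\[
\Gamma_0=\frac{\Pi\gamma^{\otimes N}\Pi}{\tr\Pi\gamma^{\otimes N}\Pi},\qquad \Gamma_t=e^{-iLtH}\,\Gamma_0\,e^{iLtH}.
\]
We denote by $\gamma_t^{(m)}$ the $m$-particle marginal of $\Gamma_t$, with trace one. An \emph{observable} is a finite sum $J(q,v)=\sum_ne^{2\pi inq}J_n(v)$ with $J_n\in C_0^\infty(\bR^3)$. Its quantization is $\Op(J)=\sum_ne^{2\pi inx^1/L}J_n(-i\nabla)$.

\begin{theorem}\label{thm:main}
Let $V$ be as above, let $T<\infty$, and let $f$ be a solution of \eqref{eq:B} on $[0,T]$. Suppose that $f_0>0$ almost everywhere, that $\int f_0=1$, and that for some $C_0,\beta>0$
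\begin{equation}\label{eq:gauss}
0\le f_t(q,v)\le C_0e^{-\beta\jv v^2},\qquad 0\le t\le T,\qquad \jv v^2=1+|v|^2 .
\end{equation}
Let $w=\sqrt N$. Then, for every $t\in[0,T]$, every $m\ge1$ and all observables $J_1,\dots,J_m$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\,\lim_{L\to\infty}\ \tr\,\big(\Op(J_1)\otimes\dots\otimes\Op(J_m)\big)\gamma^{(m)}_t=\prod_{i=1}^m\int J_if_t\,dq\,dv .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $V$ is bounded. Let $f_0=f_0(v)$ be an almost everywhere positive probability density which is bounded by a Gaussian. Then \eqref{eq:B} has a global solution, and \eqref{eq:main} holds for all $t\ge0$.
\end{corollary}

Bose statistics enters \eqref{eq:B} only through ${\sf a}_s$. There are no Uehling-Uhlenbeck terms, because the occupation numbers are of order $1/L$. At low energy the total cross section is $8\pi a_0^2$, where $a_0$ is the scattering length of $-\Delta+V$.

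The field changes velocities by only $O(L^{-3/4})$. Its sole purpose is to prevent interference between different sequences of collisions. This is the mechanism by which a magnetic field suppresses weak localization \cite{AKLL}. We do not know how to remove it.

The proof uses several known ideas. Semiclassical limits in which a scatterer acts through its scattering matrix were studied by Nier \cite{Ni}. Kinetic limits for stochastic particles on a line, with finitely many velocities, were obtained in \cite{CP,Re}. Lemma \ref{lm:hist} uses Bony's functional \cite{Bo}. The decomposition into collision clusters goes back to Sinai \cite{Si}; see \cite{PSW,BGSS1} for its use in kinetic theory. The forward-backward system \eqref{eq:fb} is of the type introduced in \cite{BGSS2}, and the iteration over short time intervals is modelled on \cite{DHM}. The main new points are the reduction of the quantum dynamics to a Markov process (Proposition \ref{prop:low}) and a notion of independence which that process preserves (Proposition \ref{prop:step}).

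\section{The Collision Process}

On the scale $L$ the tube is a circle, and two particles interact only when their positions on it cross. We first describe a single crossing.

Let two particles have total momentum $P$. Their relative coordinate $r$ is governed by $\fh=-\Delta+V$, acting on functions whose transverse Fourier modes lie in $\cL=P^\perp/2+(2\pi/w)\bZ^2$. Here $r^1\in\bR$ and $V$ is periodized in $r^\perp$. There are four such lattices $\cL$. The open channels at energy $E$ form the finite set
\[
\cK_E=\{k:\ |k|^2=E,\ k^1>0,\ k^\perp\in\cL\}.
\]
We use the following standard facts of scattering theory with cylindrical ends \cite{Ly,Ch,CD}. (A fourfold cover reduces all four lattices to the periodic case.) There is a discrete set of exceptional energies, containing the thresholds $|\kappa|^2$, $\kappa\in\cL$, outside of which the following hold.
\begin{itemize}
\item[(S1)] For $k\in\cK_E$ there is a unique even solution of $\fh\psi_k=E\psi_k$ such that, for $r^1>0$,
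\begin{equation}\label{eq:psi}
\psi_k(r)=e^{-ik\cdot r}+\sum_{k'\in\cK_E}(k^1/k'^1)^{1/2}S_{k'k}\,e^{ik'\cdot r}+\psi_k^{\rm loc}(r),\qquad \psi_k^{\rm loc}\in L^2 .
\end{equation}
Both $S_{k'k}$ and $\psi_k^{\rm loc}\in L^2$ are smooth in $E$.
\item[(S2)] The matrix $S$ is unitary and symmetric.
\item[(S3)] The map $a\mapsto(16\pi^3)^{-1/2}\int_{k^1>0}a(k)\psi_k\,dk$ is an isometry which intertwines $|k|^2$ with $\fh$. Here $dk$ is normalized like $dv$.
\end{itemize}

The \emph{collision process} on $\cX^n$ is defined as follows. The particles move freely, $\dot q_j=v_j^1$, until two positions coincide. At such a \emph{crossing}, let $v$ and $v_*$ be the two velocities, ordered so that $u=v^1-v_*^1>0$. Put $P=v+v_*$ and $k=(v-v_*)/2$. With probability $|S_{k'k}|^2$ the velocities are replaced by $v'=P/2+k'$ and $v_*'=P/2-k'$. The crossing is a \emph{collision} if $k'\ne k$. This happens with probability $p=p(v,v_*)=1-|S_{kk}|^2$.

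A \emph{history} is a path obtained by choosing an open channel at every crossing. It is \emph{nondegenerate} on $[0,t]$ if its crossings occur at distinct times in $(0,t)$, with $u\neq0$ and at non-exceptional energies. We write $\cP_tG$ for the density of the process at time $t$ if its initial density is $G$.

\begin{lemma}\label{lm:hist}
Fix $n$, $w$ and $t$.
\begin{itemize}
\item[i)] For almost every $Z\in\cX^n$ there are finitely many histories starting at $Z$, and all of them are nondegenerate on $[0,t]$.
\item[ii)] Let $\fm_n$ be the measure on histories obtained by integrating the initial point with $dZ$ and giving each history the weight $\prod_{\rm collisions}|S_{k'k}|^2$. The same measure is obtained if the configuration at any other time is integrated with $dZ$. If a crossing of $i$ and $j$ is marked, the configuration at that crossing is integrated with the flux measure $|u|\,\delta(q_i-q_j)\,dZ\,ds$.
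\end{itemize}
\end{lemma}

\begin{proof}
Free motion preserves $dZ$, and converts it into the flux measure at a crossing. A jump between two given channels preserves the flux measure, since $|u|\,dv^1dv_*^1=2\,dP^1dE$. This gives ii). Degenerate crossings have flux measure zero. By induction on the number of crossings, almost every $Z$ has no history that meets one.

To count crossings, let $\sigma$ be the periodic function with $\sigma(y)=\frac12-y$ on $(0,1)$, and consider $\sum_{i<j}\sigma(q_i-q_j)(v_i^1-v_j^1)$. This quantity is bounded in terms of $n$ and the energy, and so is its derivative between crossings. At a crossing it increases by $(u+u')/2$, where $u'=2k'^1$. Indeed, the terms involving a third particle do not change, by conservation of momentum. Hence $\sum_{\rm crossings}(u+u')$ is bounded on $[0,t]$.

Since $u^2-u'^2\in(2\pi/w)^2\bZ$, we have $u+u'\ge2\pi/w$ whenever $u'\ne u$. The longitudinal velocities therefore change a bounded number of times, and so the number of crossings is bounded.
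\end{proof}

The Schr\"odinger evolution is approximately a sum of amplitudes over histories. Different histories could end at the same point and interfere. The field gives each history a large phase, and the initial distribution averages the phase differences out. This leads to the following result, which is proved in Section \ref{sec:low}.

\begin{proposition}[Low density limit]\label{prop:low}
For fixed $N$, $w$, $t\ge0$ and $m\le N$,
\[
\lim_{L\to\infty}\tr\,\big(\Op(J_1)\otimes\dots\otimes\Op(J_m)\big)\gamma^{(m)}_t=\int_{\cX^N}\prod_{i=1}^mJ_i(z_i)\;\cP_t\big((f_0^w)^{\otimes N}\big)\,dZ .
\]
\end{proposition}

Typically $p$ is of order $w^{-2}$. For $w^2=N$ each particle crosses about $N$ others per unit time, and collides with a few of them. Let $B_w=B_w(v,v_*;dv'dv_*')$ be the measure which gives the mass $w^2|u||S_{k'k}|^2$ to each outcome $k'\ne k$. Its total mass is
\[
\nu_w(v,v_*)=w^2|u|\,p(v,v_*).
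\]
By (S2) and the proof of Lemma \ref{lm:hist}, the measure $dv\,dv_*B_w$ is invariant under exchanging the two particles, and under exchanging $(v,v_*)$ with $(v',v_*')$. Set $Q_w(a,a)=\int dv_*\int B_w(a'a_*'-aa_*)$, and let $\nu=|k|\int|{\sf a}_s|^2d\omega$ be the total rate in \eqref{eq:B}. The next lemma is proved in Appendix \ref{app:S}.

\begin{lemma}\label{lm:rates}
Let $\beta>0$.
\begin{itemize}
\item[i)] $\int\nu_w(v,v_*)^2e^{-\beta|v_*|^2}dv_*\le C_\beta\jv v^4$, uniformly in $w$. The same bound holds for $\nu$.
\item[ii)] If $0\le a_w\le Ce^{-\beta\jv v^2}$ and $a_w\to a$ in $L^1(\bR^3)$ as $w\to\infty$, then $Q_w(a_w,a_w)\to Q(a,a)$ in $L^1(e^{\beta\jv v^2/4}dv)$.
\end{itemize}
\end{lemma}

We have no pointwise bound on $\nu_w$, and $p$ is not small at slow crossings. We do know that $\nu_w$ is bounded on average over one of the two velocities. The proof of the kinetic limit is arranged so that such an average is always available.

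\medskip
{\it Notation.} Constants $C$ may depend on $V$, $C_0$ and $\beta$, and further dependence is shown by a subscript. In Section \ref{sec:low} they may also depend on $N$, $w$, $t$ and the initial point. We write $G^{(j)}$ for the $j$-particle marginal of $G$, and $\|g\|_*=\int\jv v^2|g|\,dz$. For a group of particles, $\cE=\sum_j\jv{v_j}^2$. The symbol $o(1)$ refers to $L\to\infty$ in Section \ref{sec:low}, and to $N\to\infty$ elsewhere.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After changing $C_0$ and $\beta$, we may assume that $f^w$ also satisfies \eqref{eq:gauss}. By \eqref{eq:gauss} and Lemma \ref{lm:rates} i), $f$ conserves mass and energy. Moreover $f_t(q+tv^1,v)\ge e^{-Ct\jv v^2}f_0(q,v)$, so $f_t>0$ almost everywhere.

\medskip
{\it Step 1. Reduction to the collision process.} By Proposition \ref{prop:low} it is enough to show that the $m$-particle marginal of $\cP_t((f_0^w)^{\otimes N})$ converges to $f_t^{\otimes m}$ in $L^1$.

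\medskip
{\it Step 2. Independence of one particle from all the others.} Consider a sequence, indexed by $N$, of symmetric probability densities $G$ on $\cX^n$, where $n/N\to1$. We call it \emph{admissible for $f_s$} if
\begin{equation}\label{eq:adm}
\|G-f_s^w\otimes G^{(n-1)}\|_1\to0,\qquad \|G^{(1)}\|_*\to\|f_s\|_* .
\end{equation}
Integrating out variables does not increase the first norm. Hence, for each fixed $\ell$, the sequence $G^{(n-\ell)}$ is admissible too, and the triangle inequality gives
\begin{equation}\label{eq:adml}
\|G-(f_s^w)^{\otimes\ell}\otimes G^{(n-\ell)}\|_1\to0 .
\end{equation}

{\it Step 3. Propagation of independence.} In Sections \ref{sec:trees} and \ref{sec:step} we prove the following statement.

\begin{proposition}\label{prop:step}
There is $\delta=\delta(V,C_0,\beta)>0$ with the following property. If $G$ is admissible for $f_s$, if $0\le t\le\delta$ and if $s+t\le T$, then $\cP_tG$ is admissible for $f_{s+t}$.
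\end{proposition}

{\it Step 4. Conclusion.} The sequence $(f_0^w)^{\otimes N}$ is admissible for $f_0$. Since $\delta$ does not depend on $s$, finitely many applications of Proposition \ref{prop:step} show that $\cP_t((f_0^w)^{\otimes N})$ is admissible for $f_t$. Now \eqref{eq:adml} gives the convergence required in Step 1.
\end{proof}

Corollary \ref{cor} follows from the theorem and Lemma \ref{lm:hom}, which provides \eqref{eq:gauss} for every $T$.

\section{Propagation of Wave Packets}\label{sec:low}

In this section $N$ and $w$ are fixed. Let $U(s)=e^{-iLsH}$, acting on functions of arbitrary symmetry. It is understood that $U(s)$ first sets a function to zero where hard cores overlap. Let $\cS$ be $(N!)^{-1/2}$ times the sum of all permutation operators.

Take $Z=(q,v)\in\cX^N$, lift $q$ to $\bR^N$, and choose a time $s_0$. For $\xi\in\bR^N$ let $e_\xi$ be the plane wave with momenta $(\xi_j,v_j^\perp)$, and let $\epsilon(\xi)$ be its kinetic energy. A \emph{packet} is a free solution
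\begin{equation}\label{eq:packet}
\Phi(s)=\frac{L^{N/4}}{(2\pi)^{N/2}w^N}\int b_L\big(\sqrt L(\xi-v^1)\big)\,e^{-iL\xi\cdot q-iL(s-s_0)\epsilon(\xi)}\,e_\xi\,d\xi ,
\end{equation}
where the functions $b_L$ form a bounded family in $C_0^\infty(\bR^N)$. It \emph{follows the lines} $q(s)=q+(s-s_0)v^1$. Changing $s_0$ along these lines multiplies $b_L(\zeta)$ by a constant phase and by $e^{ic|\zeta|^2}$ with $c$ independent of $L$. Thus the class of packets does not depend on $s_0$.

For bounded $s$, integration by parts shows that $\Phi(s)$ and its derivatives are $O(L^{-\infty})$ in $L^2$ outside the region $|x^1-Lq(s)|\le L^{9/16}$. We regard $\Phi$ as a function on $\Omega^N$ by periodization. Its norm is $\|b_L\|_2+o(1)$, and
\begin{equation}\label{eq:obs}
\Op(J)_j\Phi(s)=J(q_j(s),v_j)\,\Phi(s)+o(1).
\end{equation}
By Poisson summation, $\phi_{z_1}\otimes\dots\otimes\phi_{z_N}$ is the initial value of a packet $\Phi_Z$.

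For a path of the $N$ particles, put
\[
\alpha(s)=\sum_j\big({\bf e}\cdot v_j(s)\big)e^{2\pi iq_j(s)},\qquad \Theta(s_1,s_2)=L^{1/4}\,{\rm Re}\int_{s_1}^{s_2}\alpha(s)\,ds .
\]

\begin{lemma}[Free flight]\label{lm:free}
Suppose that the lines of a packet $\Phi$ keep mutual distances at least $cL^{-3/8}$ on a bounded interval $[s_1,s_2]$. Then $U(s_2-s_1)\Phi(s_1)=e^{i\Theta(s_1,s_2)}\Phi(s_2)+o(1)$.
\end{lemma}

\begin{proof}
Let $\vartheta_s$ be a smooth cutoff in $x^1-Lq(s)$, equal to one within distance $2L^{9/16}$ of the origin and to zero beyond $3L^{9/16}$. The interaction vanishes on its support, and the terms containing derivatives of $\vartheta_s$ are $O(L^{-\infty})$.

On the packet, the magnetic part of $H$ acts as $-\sum_jA(x_j)\cdot v_j+O(L^{-3/2})$. On the support of $\vartheta_s$ we have $|A(x_j)-A(Lq_j(s))|\le CL^{-19/16}$. Therefore
\[
\|(i\partial_s-LH)\,e^{i\Theta(s_1,s)}\vartheta_s\Phi(s)\|\le CL^{-3/16},
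\]
and Duhamel's formula concludes the proof.
\end{proof}

\begin{lemma}[One crossing]\label{lm:cross}
Suppose that exactly two lines of a packet $\Phi$ meet at time $s_0$, with $u\ne0$, relative momentum $k$ and non-exceptional energy $E$. Put $s_\pm=s_0\pm L^{-3/8}$. For each $k'\in\cK_E$ there is a packet $\Phi_{k'}$ which follows the outgoing lines of channel $k'$, such that
\[
U(s_+-s_-)\,\cS\Phi(s_-)=\sum_{k'}\cS\Phi_{k'}(s_+)+o(1),\qquad \|\Phi_{k'}\|=|S_{k'k}|\,\|\Phi\|+o(1).
\]
The map $\Phi\mapsto\Phi_{k'}$ commutes with longitudinal translations of the whole system.
\end{lemma}

\begin{proof}
Let the two particles be $1$ and $2$, with $v^1_1>v^1_2$. Use $s_0$ as the reference time in \eqref{eq:packet}, and choose the lift so that $q_1=q_2$. The plane wave $e_\xi$ contains a factor $e^{ik\cdot r}$, where $r=x_1-x_2$ and now $k^1=(\xi_1-\xi_2)/2$. Replace this factor by $\psi_k(r)$, and call the result $\Psi(s)$.

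The function $\Psi$ is invariant under the transposition $\tau$ of particles $1$ and $2$. It solves the Schr\"odinger equation on the infinite tube with the single interaction $V(x_1-x_2)$ and no field. By (S3) and $V\ge0$, it is bounded in $H^1$.

Insert \eqref{eq:psi}. In the region $r^1>0$ the first term gives $\tau\Phi(s)$. In the term with index $k'$ we change variables from $k^1$ to $k'^1$, with $dk'^1/dk^1=k^1/k'^1$. The energy is unchanged, and so is $\xi\cdot q$, because $q_1=q_2$. This term is therefore a packet $\Phi_{k'}$. Its profile is $b_L$ in the new variables, multiplied by $(k'^1/k^1)^{1/2}S_{k'k}$. This gives the stated norm and the covariance under translations.

In the term with $\psi_k^{\rm loc}$, at $s=s_\pm$, we integrate by parts in $k^1$. The derivative of the phase is of order $L^{5/8}$, while a derivative of the amplitude costs $L^{1/2}$. So this term is $O(L^{-\infty})$.

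The packets $\Phi$ and $\Phi_{k'}$ are concentrated in $r^1<0$ at time $s_-$, and in $r^1>0$ at time $s_+$. Using the symmetry of $\Psi$ in the region $r^1<0$, we obtain
\begin{equation}\label{eq:inout}
\Psi(s_-)=(1+\tau)\Phi(s_-)+o(1),\qquad \Psi(s_+)=(1+\tau)\sum_{k'}\Phi_{k'}(s_+)+o(1).
\end{equation}

Let $\vartheta$ be a smooth cutoff in $x^1-Lq$ on the scale $L^{3/4}$. On its support all other pairs are far apart, so $\vartheta\Psi$ is in the domain of $H$. The commutator $[\Delta,\vartheta]$ and the magnetic terms both have norm $O(L^{-3/4})$ from $H^1$ to $L^2$. Hence $\|(i\partial_s-LH)\vartheta\Psi\|\le CL^{1/4}$, and the integral of this bound over $[s_-,s_+]$ is $O(L^{-1/8})$. By \eqref{eq:inout}, $\vartheta\Psi(s_\pm)=\Psi(s_\pm)+o(1)$. Apply $\cS$ and use $\cS\tau=\cS$.
\end{proof}

For a history $h$ we write $\alpha_h$ and $\Theta_h=\Theta(0,t)$ for the quantities defined above.

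\begin{lemma}[Distinct histories have distinct phases]\label{lm:phase}
For almost every $Z$, any two distinct histories $h,h'$ on $[0,t]$ starting at $Z$ satisfy $I_{hh'}:=\int_0^t(\alpha_h-\alpha_{h'})\,ds\ne0$.
\end{lemma}

\begin{proof}
Let $Z$ be as in Lemma \ref{lm:hist} i). Suppose that $h$ and $h'$ first differ at time $s_0$, where they choose the channels $k'\ne k''$. For small $s>0$, the difference $(\alpha_h-\alpha_{h'})(s_0+s)$ is a nonvanishing factor times
\[
\sum_\pm{\bf e}\cdot(\tfrac P2\pm k')\,e^{\pm2\pi ik'^1s}-\sum_\pm{\bf e}\cdot(\tfrac P2\pm k'')\,e^{\pm2\pi ik''^1s}.
\]
Suppose that this vanishes identically. If $k'^1=k''^1$, comparing coefficients gives ${\bf e}\cdot k'={\bf e}\cdot k''$. If $k'^1\ne k''^1$, the four frequencies are distinct, so all coefficients vanish and again ${\bf e}\cdot k'={\bf e}\cdot k''$. Since $\sqrt2$ is irrational, it follows that $k'^\perp=k''^\perp$, and hence that $k'=k''$. This contradiction shows that $\alpha_h-\alpha_{h'}$ is nonzero on a set of positive measure.

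Now add a constant $c$ to all longitudinal velocities. The histories are carried along, and $I_{hh'}$ becomes $\int_0^te^{2\pi ics}(\alpha_h-\alpha_{h'})\,ds$. This is a nonzero entire function of $c$, so it has countably many zeros. Fubini's theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Apply Lemmas \ref{lm:free} and \ref{lm:cross} successively along each of the finitely many histories. The contribution of the intervals $[s_-,s_+]$ to $\Theta_h$ is $O(L^{-1/8})$. For almost every $Z$ we obtain
\[
U(t)\,\cS\Phi_Z(0)=\sum_he^{i\Theta_h}\cS\Phi_h(t)+o(1).
\]
Here $\Phi_h$ is a packet which follows the final lines of $h$. The final positions are distinct, so $\|\cS\Phi_h(t)\|^2$ converges to the probability of $h$ in the collision process.

Let ${\bf J}$ be the symmetrization over all $N$ particles of $\bigotimes_i\Op(J_i)$, and let $J_h$ be the value of the symmetrized symbol at the endpoint of $h$. By \eqref{eq:obs}, the expectation of ${\bf J}$ in the above state is
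\begin{equation}\label{eq:double}
\sum_{h,h'}e^{i(\Theta_h-\Theta_{h'})}J_h\,\big\langle\cS\Phi_{h'}(t),\cS\Phi_h(t)\big\rangle+o(1).
\end{equation}
The operator $N!\,\Pi\gamma^{\otimes N}\Pi$ is the integral of $|\cS\Phi_Z(0)\rangle\langle\cS\Phi_Z(0)|$ against $(f_0^w)^{\otimes N}dZ$, with the hard core region removed. Its trace tends to one by dominated convergence. So we have to integrate \eqref{eq:double} against $(f_0^w)^{\otimes N}$.

We first integrate over a common translation $q_j\mapsto q_j+y$, $y\in\bT$. The scalar products in \eqref{eq:double} are bounded, and by Lemma \ref{lm:cross} they do not depend on $y$. The phase difference is $L^{1/4}{\rm Re}(e^{2\pi iy}I_{hh'})$. For $I\neq0$ and $g\in L^1(\bT)$,
\[
\int_\bT g(y)\exp\big(iL^{1/4}{\rm Re}(e^{2\pi iy}I)\big)\,dy\to0,
\]
by the Riemann-Lebesgue lemma on the two arcs where the phase is monotone. By Lemma \ref{lm:phase}, only the terms $h=h'$ survive. The expectation of ${\bf J}$ is bounded uniformly in $Z$ and $L$, so dominated convergence applies to the remaining variables.
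\end{proof}

\section{Estimates on Collision Trees}\label{sec:trees}

We turn to Proposition \ref{prop:step}. From now on $w^2=N$. We shift time so that the initial time is $0$, and we write $f$ for $f^w$. Put $M(v)=C_0e^{-\beta\jv v^2/4}$. By Lemma \ref{lm:rates} i) there is $C_1$ such that
\begin{equation}\label{eq:C1}
\int\nu_w(v,v_*)M(v_*)\,dv_*\le C_1\jv v^2 .
\end{equation}
Set $\theta=4C_1$, and let $t\le\delta\le\beta/(4\theta)$.

A history $\omega$ of $\ell$ particles on $[0,t]$ is a \emph{tree} if it has exactly $\ell-1$ collisions and these connect all the particles. On trees we define the measures
\[
\ft_\ell=\frac{N^{\ell-1}}{\ell!}\prod_{j=1}^\ell f_0(z_j(0))\;\fm_\ell,\qquad \ft=\sum_{\ell\ge1}\ft_\ell .
\]
The loss rate predicted by the Boltzmann equation, and its integral along a tree, are
\[
\lambda(s,q,v)=\int\nu_w(v,v_*)f_s(q,v_*)\,dv_*,\qquad \Lambda_0(\omega)=\sum_j\int_0^t\lambda(s,z_j(s))\,ds\le C_1t\,\cE .
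\]
For $K\ge1$, a tree is \emph{regular} if $\cE\le K$ and if, at each of its collisions, both $p(v,v_*)$ and $p(v',v_*')$ are at most $K/N$. In particular $\ell\le K$. Let $\ft^K_\ell$ and $\ft^K$ be the restrictions of $\ft_\ell$ and $\ft$ to regular trees.

\begin{lemma}\label{lm:tree}
\begin{itemize}
\item[i)] For $\ph\ge0$ and $s\in[0,t]$ we have $\int e^{\beta\cE/2}\sum_j\ph(z_j(s))\,d\ft\le\int M\ph\,dz$.
\item[ii)] Define $X$ by $\int X\ph\,dz=\int e^{-\Lambda_0}\sum_j\ph(z_j(t))\,d\ft$. Then $\|X-f_t\|_*\to0$.
\item[iii)] $\int\cE\,d(\ft-\ft^K)\le CK^{-1/4}$.
\item[iv)] The regular trees which pass through a given $\ell$-particle configuration at a given time have total weight $\sum\prod_{\rm collisions}|S_{k'k}|^2\le C_KN^{-(\ell-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Mark a point $(s,z)$ on one of the trajectories of a tree. Call a free segment a \emph{final leg} if it ends at time $t$, and an \emph{initial leg} if it starts at time $0$. The tree can be built from the free line through $(s,z)$ by successively attaching collisions to final or initial legs, on the side away from the marked point. Each attachment adds one particle.

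For an attachment to a final leg, we parametrize $\fm_\ell$ by initial configurations. The position of the new particle can be traded for the collision time $s'$, with Jacobian $|u|$. So the attachment multiplies the measure by $N^{-1}ds'\,dv_*B_w$. For an attachment to an initial leg we parametrize by final configurations, as Lemma \ref{lm:hist} ii) allows. By (S2) the factor is the same, with $v_*$ now the velocity of the second outgoing particle. The factor $1/\ell!$ cancels the number of labellings of a marked tree.

Cutting at the marked point splits the tree into two parts. It follows that
\[
\int e^{-\Lambda_0}\sum_j\ph(z_j(s))\,d\ft=\int\ph(z)\,X^-(s,z)\,X^+(s,z)\,dz ,
\]
where $X^-$ and $X^+$ are the total weights of the parts attached before and after the marked point. Let $D=\partial_s+v^1\partial_q$. Decomposing each part at its collision next to the marked point shows that $(X^-,X^+)$ is the minimal nonnegative solution, in integral form, of
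\begin{equation}\label{eq:fb}
\begin{aligned}
(D+\lambda)X^-&=\int dv_*\int B_w\,X^+(v_*)X^-(v')X^-(v'_*),&X^-(0)&=f_0,\\
(-D+\lambda)X^+&=\int dv_*\int B_w\,X^-(v_*)X^+(v')X^+(v'_*),&X^+(t)&=1 .
\end{aligned}
\end{equation}

{\it Proof of i).} The weight $e^{\beta\cE/2}$ in place of $e^{-\Lambda_0}$ corresponds to setting $\lambda=0$ and replacing $f_0$ by $f_0e^{\beta\jv v^2/2}$. Put
\[
\bar X^-=C_0e^{(\theta s-\beta/2)\jv v^2},\qquad \bar X^+=e^{\theta(t-s)\jv v^2},\qquad \bar M=\bar X^-\bar X^+\le M .
\]
Conservation of energy gives $\bar X^\pm(v')\bar X^\pm(v_*')=\bar X^\pm(v)\bar X^\pm(v_*)$. By \eqref{eq:C1}, the right sides of \eqref{eq:fb} at $\bar X$ are thus at most $C_1\jv v^2\bar X^\mp\le\pm D\bar X^\mp$. So $\bar X$ is a supersolution, and it dominates the minimal solution. This proves i), and also the bound $X^\pm\le\bar X^\pm$.

\smallskip
{\it Proof of ii).} The pair $(f,1)$ is bounded by $(\bar X^-,\bar X^+)$ as well. It satisfies \eqref{eq:fb} up to the error $e_w=Df-Q_w(f,f)$ in the first equation. Averaging in $v^\perp$ commutes with $D$. Hence \eqref{eq:B}, Lemma \ref{lm:rates} and dominated convergence give
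\[
\int_0^t\!\!\int|e_w|\,e^{\beta\jv v^2/4}\,dz\,ds\to0 .
\]
Let $d^-=|X^--f|/\bar X^-$ and $d^+=|X^+-1|/\bar X^+$. Both are at most one. Subtracting the equations and dropping the terms with $\lambda$, we find
\begin{align*}
(D+\theta\jv v^2)\,\bar Md^-&\le|e_w|\bar X^++\int dv_*\!\int B_w\,\bar M\bar M_*\big(d^+(v_*)+d^-(v')+d^-(v_*')\big),\\
(-D+\theta\jv v^2)\,\bar Md^+&\le\int dv_*\!\int B_w\,\bar M\bar M_*\big(d^-(v_*)+d^+(v')+d^+(v_*')\big).
\end{align*}
Integrate over $s$ and $z$, and add. By \eqref{eq:C1} and the symmetries of $B_w$, the six collision terms contribute at most $3C_1\iint\jv v^2\bar M(d^++d^-)$. This is absorbed by the left side. Since $X=X^-(t)$, we get $\|X-f_t\|_1\le\iint|e_w|\bar X^+\to0$. The common Gaussian bound gives convergence in $\|\cdot\|_*$.

\smallskip
{\it Proof of iii).} By i), the trees with $\cE>K$ contribute $O(e^{-\beta K/4})$. For the other irregular trees we mark a collision at which the condition on $p$ fails. Its four legs carry parts bounded by $\bar X^\pm$. By the symmetry of $B_w$, these trees contribute at most
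\[
C\iint\nu_w\,{\bf 1}(\nu_w>K|u|)\,MM_*\,dv\,dv_* .
\]
If $\nu_w>K|u|$, then $|u|<K^{-1/2}$ or $\nu_w>K^{1/2}$. By Lemma \ref{lm:rates} i),
\begin{equation}\label{eq:irr}
\iint{\bf 1}(p>K/N)\,MM_*\,dv\,dv_*\le CK^{-1/2}.
\end{equation}
The Schwarz inequality and Lemma \ref{lm:rates} i) now give iii).

\smallskip
{\it Proof of iv).} Follow the tree forward and backward from the given time. The speeds are bounded, so at each stage there are at most $C_K$ crossings at which the next collision can occur. The outcomes at that crossing have total weight at most $K/N$, in either direction of time.
\end{proof}

\section{Propagation of Independence}\label{sec:step}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $G$ be admissible for $f_0$. Let $\bP_G$ be the law of the process on $[0,t]$, and let $g_s$ be the one-particle marginal of $\cP_sG$. A \emph{cluster} is a connected component of the graph of collisions during $[0,t]$. We may assume that $f$ is defined on $[0,\delta]$, since otherwise we shorten this interval. Define
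\[
\varepsilon=\sup\ \limsup_{N\to\infty}\int_0^\delta\|g_s-f_s\|_*\,ds ,
\]
where the supremum runs over all sequences admissible for $f_0$. It is finite by conservation of energy.

\medskip
{\it Step 1. Separation of one cluster.} Fix $K$ and $\ell\le K$. Let $E_\ell$ be the event that $\{1,\dots,\ell\}$ is a cluster and that its history $\omega$ is a regular tree. Let $\omega'$ be the history of the other particles. The probability of a history is a product over its crossings. On $E_\ell$ the crossings between $\omega$ and $\omega'$ contribute the factor
\[
W(\omega,\omega')=\prod_{\text{crossings between }\omega\text{ and }\omega'}(1-p).
\]
We claim that, in total variation,
\begin{equation}\label{eq:sep}
N^{\ell-1}\,\bP_G\big|_{E_\ell}=\ell!\;W(\omega,\omega')\,\ft^K_\ell(d\omega)\,\bP_{G^{(n-\ell)}}(d\omega')+o(1).
\end{equation}
By Lemma \ref{lm:tree} iv), the probability of $E_\ell$ given any initial configuration is at most $C_KN^{-(\ell-1)}$. So by \eqref{eq:adml} we may replace $G$ by $f_0^{\otimes\ell}\otimes G^{(n-\ell)}$.

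After this replacement, \eqref{eq:sep} is exact except for the factors $1-p$ from those crossings inside $\omega$ which are not collisions. Mark one such crossing. By Lemma \ref{lm:hist} ii) and Lemma \ref{lm:tree} iv), omitting these factors changes the measure by at most
\[
C_K\iint_{\cE\le K}|u|\,p\,dv\,dv_*\le C_K/N .
\]
This proves \eqref{eq:sep}.

\medskip
{\it Step 2. The effect of the other particles.} Let $\Lambda=\sum p$ and $\Lambda_2=\sum p^2$, with the sums taken over the crossings between $\omega$ and $\omega'$. Then $|W-e^{-\Lambda}|\le\Lambda_2$. Let $\bE'$ denote expectation over $\omega'$ with the law $\bP_{G^{(n-\ell)}}$, and let $\tilde g_s$ be $(n-\ell)/N$ times the one-particle density of that process. For almost every $\omega$,
\begin{equation}\label{eq:hazard}
\bE'\Lambda=\sum_{j\le\ell}\int_0^tds\int dv_*\,\nu_w(v_j(s),v_*)\,\tilde g_s(q_j(s),v_*).
\end{equation}
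To see this, translate $\omega$ by $y$ and integrate both sides against a test function of $y$. On the left, change variables from $y$ to the crossing time. The Jacobian is $|u|$, and $|u|p=\nu_w/N$. Thus \eqref{eq:hazard} holds for almost every translate, which is enough because $\fm_\ell$ is translation invariant. The same formula holds for $\bE'\Lambda_2$, with $\nu_wp$ in place of $\nu_w$.

Put $Y(\omega)=|\bE'\Lambda-\Lambda_0|+\bE'\Lambda_2$. Since $\cE\ge\ell$, we have $\cE\le Ce^{-\beta\ell/4}e^{\beta\cE/2}$. Lemma \ref{lm:tree} i), \eqref{eq:hazard} and \eqref{eq:C1} give
\[
\int\cE\,Y\,d\ft_\ell\le Ce^{-\beta\ell/4}\Big(\int_0^t\|\tilde g_s-f_s\|_*\,ds+\iint\nu_w\,p\,MM_*\,dv\,dv_*\Big).
\]
The last integral tends to zero, by \eqref{eq:irr} with $K=\sqrt N$ and Lemma \ref{lm:rates} i). The sequence $G^{(n-\ell)}$ is admissible. Summing over $\ell\le K$, we conclude that
\begin{equation}\label{eq:Y}
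\limsup_{N\to\infty}\int\cE\,Y\,d\ft^K\le C\varepsilon ,
\end{equation}
with $C$ independent of $K$ and $\delta$. No information on the individual paths in $\omega'$ has been used.

\medskip
{\it Step 3. Convergence of the one-particle density.} Jensen's inequality gives
\[
\bE'W\ge e^{-\bE'\Lambda}-\bE'\Lambda_2\ge e^{-\Lambda_0}-Y .
\]
There are $\binom{n-1}{\ell-1}$ possible clusters of size $\ell$ containing particle $1$, and they correspond to disjoint events. Also $\binom{n-1}{\ell-1}N^{1-\ell}\ell!\to\ell$. Therefore \eqref{eq:sep} implies, uniformly for $0\le\ph\le\jv v^2$,
\begin{equation}\label{eq:lower}
\int\ph\,g_t\,dz\ge\int\sum_j\ph(z_j(t))\;\bE'W\,d\ft^K-o(1).
\end{equation}
By Lemma \ref{lm:tree} ii), iii) and \eqref{eq:Y}, the right side is at least
\[
\int\ph f_t\,dz-CK^{-1/4}-C\varepsilon-o(1).
\]
Choose $\ph=\jv v^2{\bf 1}(f_t>g_t)$. By conservation of mass and energy, $\|g_t\|_*-\|f_t\|_*\to0$. Hence $\|g_t-f_t\|_*=2\int\ph(f_t-g_t)+o(1)$. Letting $N\to\infty$ and then $K\to\infty$, we obtain
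\[
\limsup_{N\to\infty}\|g_t-f_t\|_*\le C\varepsilon .
\]
This holds for every $t\le\delta$ and every admissible sequence. The norms are uniformly bounded, so Fatou's lemma gives $\varepsilon\le C\delta\varepsilon$. We fix $\delta$ with $C\delta<1$. Then $\varepsilon=0$.

\medskip
{\it Step 4. The factor $W$ is deterministic.} By \eqref{eq:Y} we now have $\int Y\,d\ft^K\to0$. Taking $\ph=1$ in \eqref{eq:lower} gives $\int\ell\,\bE'W\,d\ft^K\le1+o(1)$. On the other hand, Lemma \ref{lm:tree} gives
\begin{equation}\label{eq:mass}
\int\ell\,e^{-\Lambda_0}\,d\ft^K\ge1-CK^{-1/4}-o(1).
\end{equation}
With $x=\Lambda-\Lambda_0$ it follows that
\[
\limsup_{N\to\infty}\int\ell\,e^{-\Lambda_0}\,\bE'\big(e^{-x}-1+x\big)\,d\ft^K\le CK^{-1/4}.
\]
The integrand is nonnegative, so the left side increases with $K$. It therefore vanishes for every $K$. Since $\Lambda_0$ is bounded on regular trees, $x\to0$ in measure. Hence $W-e^{-\Lambda_0}\to0$ in measure, and \eqref{eq:sep} becomes
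\begin{equation}\label{eq:prod}
N^{\ell-1}\,\bP_G\big|_{E_\ell}=\ell!\,\big(e^{-\Lambda_0}\ft_\ell^K\big)\otimes\bP_{G^{(n-\ell)}}+o(1).
\end{equation}
This holds for every admissible sequence.

Let $\varrho_\ell$ be the density of the configuration at time $t$ under $e^{-\Lambda_0}\ft^K_\ell$, and put $G_t^{[\ell]}=\cP_tG^{(n-\ell)}$. Let $\Sym$ denote the average over permutations of the particles $2,\dots,n$. Summing \eqref{eq:prod} over the possible clusters of particle $1$, and using \eqref{eq:mass}, we get
\begin{equation}\label{eq:sum}
\Big\|\cP_tG-\sum_{\ell\le K}\ell\,\Sym\big(\varrho_\ell\otimes G_t^{[\ell]}\big)\Big\|_1\le CK^{-1/4}+o(1).
\end{equation}

{\it Step 5. Recovery of independence.} In \eqref{eq:sum}, particle $1$ is correlated with the other members of its cluster. We show that these members cannot be distinguished from the particles which did not collide.

Fix $m\ge1$ and $C'>0$. We claim that, uniformly over symmetric functions $\zeta$ on $\cX^m$ with $0\le\zeta\le C'\varrho_1^{\otimes m}$,
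\begin{equation}\label{eq:hide}
\Big\|\Sym\big(\zeta\otimes G_t^{[m+1]}\big)-\Big(\int\zeta\Big)\,G_t^{[1]}\Big\|_1\to0 .
\end{equation}
Consider the process of the particles $2,\dots,n$, with law $\bP'=\bP_{G^{(n-1)}}$. Call a particle \emph{isolated} if it has no collision and $\jv v^2\le K$. We apply \eqref{eq:prod} with $\ell=1$ repeatedly. On the event that $j$ given particles are isolated, with $j$ fixed, it shows that
\begin{equation}\label{eq:iso}
\bP'=\big(e^{-\Lambda_0}\ft_1^K\big)^{\otimes j}\otimes\bP_{G^{(n-1-j)}}+o(1).
\end{equation}
Define the bounded random variable
\[
\Xi=\binom{n-1}{m}^{-1}\sum_{|I|=m}{\bf 1}(\text{all particles in $I$ are isolated})\;\frac{\zeta}{\varrho_1^{\otimes m}}\big(Z_I(t)\big).
\]
By \eqref{eq:iso} with $j=m$, the time $t$ marginal of the measure $\Xi\,\bP'$ is $\Sym(\zeta\otimes G_t^{[m+1]})+o(1)$. In particular the mean of $\Xi$ is $\int\zeta+o(1)$. In $\Xi^2$, the pairs of overlapping sets contribute $O(1/n)$. So \eqref{eq:iso} with $j=2m$ shows that the second moment of $\Xi$ is $(\int\zeta)^2+o(1)$. Thus $\Xi-\int\zeta\to0$ in $L^2(\bP')$, which proves \eqref{eq:hide}.

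By Lemma \ref{lm:tree} iv), $\varrho_\ell\le C_K{\bf 1}(\cE\le K)$. For $\jv v^2\le K$ we also have $\varrho_1(q,v)\ge c_Kf_0(q-tv^1,v)$ with $c_K>0$. The functions $f_0^w$ converge in $L^1$ to an almost everywhere positive function. Hence the set $\{\jv v^2\le K,\ \varrho_1<\eta\}$ has vanishing measure as $N\to\infty$ and then $\eta\to0$. Up to an arbitrarily small error in $L^1$, we may therefore replace $\varrho_\ell$ by $\varrho_\ell\prod_{j\ge2}{\bf 1}(\varrho_1(z_j)\ge\eta)$.

For each $z_1$, the latter function satisfies the hypothesis of \eqref{eq:hide} with $m=\ell-1$ and $C'=C_K\eta^{-m}$. Integrating \eqref{eq:hide} over the bounded set $\jv{v_1}^2\le K$, we may replace $\Sym(\varrho_\ell\otimes G_t^{[\ell]})$ in \eqref{eq:sum} by $\varrho_\ell^{(1)}\otimes G_t^{[1]}$.

By Lemma \ref{lm:tree} ii), iii), the sum $\sum_{\ell\le K}\ell\varrho_\ell^{(1)}$ is within $CK^{-1/4}+o(1)$ of $f_t$ in $L^1$. Letting $K\to\infty$, we conclude that
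\[
\|\cP_tG-f_t\otimes G_t^{[1]}\|_1\to0 .
\]
Integrating out $z_1$ shows that $G_t^{[1]}$ may be replaced here by $(\cP_tG)^{(n-1)}$. This is the first condition in \eqref{eq:adm}. The second follows from conservation of energy.
\end{proof}

\appendix
\section{Properties of the Scattering Matrix in a Wide Tube}\label{app:S}

We prove Lemma \ref{lm:rates}. The separation of the Green's function into a free part and a regular part follows Kohn and Rostoker \cite{KR}. The local bound on the spectral measure is obtained by the wave equation method \cite{Ho}.

\medskip
{\it Step 1. A formula for $S$.} Choose a smooth radial $\chi$ with $\chi=1$ for $|r|\le R+1$ and $\chi=0$ for $|r|\ge R+2$. Let $\cA=\{R+1\le|r|\le R+2\}$. The function
\[
\sigma=(-\Delta-E)(1-\chi)\psi_k=[\Delta,\chi]\psi_k
\]
is supported in $\cA$. The outgoing Green's function of the tube is
\[
G_w(r;E)=\frac1{w^2}\sum_{\kappa\in\cL}\frac{i}{2\mu}\,e^{i\mu|r^1|+i\kappa\cdot r^\perp},\qquad \mu=\sqrt{E-|\kappa|^2},\quad{\rm Im}\,\mu\ge0 .
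\]
Let $\ph_k=e^{ik\cdot r}+e^{-ik\cdot r}$. It has the same incoming part as $\psi_k$, so expansion in transverse modes gives $(1-\chi)\psi_k=\ph_k+G_w*\sigma$. We compare with \eqref{eq:psi} and write $\hat\sigma(k')=\int e^{-ik'\cdot r}\sigma\,dr$. This yields
\begin{equation}\label{eq:S}
S_{k'k}=\delta_{k'k}+\frac{i\,\hat\sigma(k')}{2w^2\sqrt{k^1k'^1}},\qquad\text{so}\qquad w^2|u||S_{k'k}|^2=\frac{|\hat\sigma(k')|^2}{2w^2k'^1}\quad(k'\ne k).
\end{equation}

{\it Step 2. The bound on $\nu_w$.} We have $p\le2|1-S_{kk}|$. By \eqref{eq:S} and an integration by parts,
\[
\nu_w\le2|\hat\sigma(k)|\le C\jv k\,\|\psi_k\|_{L^2(\cA)} .
\]
Choose an even Schwartz function $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$. Let $\rho_j(x)=\rho(x-j)+\rho(x+j)$. Then $\rho_j(\sqrt\fh)$ is a superposition of the operators $\cos(s\sqrt\fh)$ with $|s|\le1$. By finite speed of propagation, it agrees with $\rho_j(\sqrt{-\Delta_{\bR^3}})$ on functions supported in $\cA$. Hence (S3) and Bessel's inequality give
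\[
\int_{j\le|k|\le j+1}\|\psi_k\|^2_{L^2(\cA)}\,dk\le C\tr\,{\bf 1}_\cA\,\rho_j(\sqrt\fh)\,{\bf 1}_\cA\le C\jv j^2 .
\]
So the integral of $\nu_w^2$ over this shell is at most $C\jv j^4$, for each of the four lattices. Since $|v_*|\ge\big||v|-2|k|\big|$, summation over $j$ proves i) for $\nu_w$.

\medskip
{\it Step 3. Convergence of the Green's function.} Let $G_\infty=e^{i\sqrt E|r|}/(4\pi|r|)$ and $G'_w=G_w-G_\infty$. For $|r|\le2R+6$, the function $G_w'$ is a smooth solution of $(\Delta+E)G_w'=0$. We claim that
\begin{equation}\label{eq:green}
\eta_w(E):=\sup_{|r|\le2R+6}|G'_w(r;E)|\to0\qquad\text{in }L^1_{\rm loc}(dE).
\end{equation}
At $E=-1$, the method of images shows that $G_w'$ is exponentially small in $w$. The difference $G_w(r;E)-G_w(r;-1)$ is a Riemann sum for the integral over $\kappa\in\bR^2$ which represents $G_\infty(r;E)-G_\infty(r;-1)$.

The summand is $O(|\kappa|^{-3})$ for large $\kappa$, uniformly in $r$ and for bounded $E$. For bounded $\kappa$ it is $O(1+|E-|\kappa|^2|^{-1/2})$. The terms with $|E-|\kappa|^2|\le\eta$ thus contribute $O(\sqrt\eta)$ in $L^1_{\rm loc}(dE)$, uniformly in $w$. The remaining terms converge uniformly. This proves \eqref{eq:green}.

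\medskip
{\it Step 4. Convergence of the rates.} Let $\mathcal R(E)$ be the outgoing resolvent of $-\Delta+V$ in $\bR^3$. We use two standard facts \cite{DZ}: for $E>0$ outgoing solutions are unique, and $\mathcal R(E)$ is continuous in $E$ as a map from $L^2_{\rm comp}$ to $L^2_{\rm loc}$. For a solution $\ph$ of $(\Delta+E)\ph=0$ on the ball $\mathcal B=\{|r|<R+4\}$, put
\[
\mathcal T\ph=[\Delta,\chi]\big((1-\chi)\ph-\mathcal R(E)[\Delta,\chi]\ph\big).
\]
By interior elliptic regularity, $\|\mathcal T\ph\|_2\le C\|\ph\|_{L^2(\mathcal B)}$, locally uniformly in $E>0$. For $\ph=\ph_k$ the large bracket is the even scattering solution in $\bR^3$. Hence $\widehat{\mathcal T\ph_k}(k')=4\pi{\sf a}_s(k,k')$.

Now take $\ph=\ph_k+G_w'*\sigma$. On $\mathcal B$, the function $\psi_k-(1-\chi)\ph$ equals $G_\infty*\sigma$ outside the support of $\chi$. It therefore extends to an outgoing function on $\bR^3$, and $-\Delta+V-E$ maps this function to $-[\Delta,\chi]\ph$. By uniqueness, $\sigma=\mathcal T(\ph_k+G'_w*\sigma)$. If $\eta_w(E)$ is small, it follows that
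\[
\sup_{k,k'\in\cK_E}|\hat\sigma(k')-4\pi{\sf a}_s(k,k')|\le C\eta_w(E),
\]
locally uniformly in $E>0$.

For a symmetric function $F(v,v_*)$ let $\cC_wF=\int B_w\,(F(v',v_*')-F(v,v_*))$. Let $\cC F$ be the corresponding expression in \eqref{eq:B}, so that $Q(a,a)=\int\cC(a\otimes a)\,dv_*$. Suppose that $F$ is continuous, with compact support in $\{v\ne v_*\}$. By \eqref{eq:S}, $\cC_wF$ is asymptotically a Riemann sum for the measure
\[
\frac{|4\pi{\sf a}_s|^2}{2k'^1}\,\frac{dk'^\perp}{(2\pi)^2}=2|k|\,|{\sf a}_s|^2\,d\omega\qquad\text{on the hemisphere }k'^1>0 .
\]
The channels near threshold are treated as in Step 3. Since $F$ and ${\sf a}_s$ are even in $k'$, this measure acts on $F$ as the kernel of \eqref{eq:B} does. Thus $\cC_wF-\cC F\to0$ and $\nu_w-\nu\to0$, outside a set of energies whose Lebesgue measure tends to zero.

The image of $dk$ under $k\mapsto|k|^2$ has density $Cw^{-2}\sum_{|\kappa|^2<E}(E-|\kappa|^2)^{-1/2}$. By Minkowski's inequality this is bounded in $L^{3/2}_{\rm loc}$, uniformly in $w$. So the convergence also holds in measure with respect to $dk$. Fatou's lemma now gives i) for $\nu$. Since $|\cC_wF|\le C\nu_w$ is locally bounded in $L^2$, we also get $\cC_wF\to\cC F$ in $L^1$.

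Finally, suppose that $|F|\le Ce^{-\beta\cE}$. The symmetry of $B_w$, the Schwarz inequality and i) give
\[
\iint|\cC_wF|\,e^{\beta\cE/4}\le2\iint\nu_w|F|\,e^{\beta\cE/4}\le C\|F\|_1^{1/2},
\]
and the same bound holds for $\cC$. Part ii) follows by approximating $a\otimes a$ with continuous functions as above. \qed

\section{Spatially Homogeneous Solutions}

\begin{lemma}\label{lm:hom}
Under the assumptions of Corollary \ref{cor}, equation \eqref{eq:B} has a global solution $f_t(v)$. For every $T$ it satisfies \eqref{eq:gauss} with some $C_0,\beta>0$.
\end{lemma}

\begin{proof}
For bounded $V\ge0$ there is no zero energy resonance, and the operator $1+V^{1/2}G_\infty V^{1/2}$ has a uniformly bounded inverse for $E\ge0$. Hence $|{\sf a}|\le C$, and by the optical theorem $\nu\le C$. So $Q$ is a bounded bilinear map on $L^1(e^{\beta|v|^2}dv)$ for each $\beta\ge0$. Conservation of mass gives a global nonnegative solution in $L^1$.

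Let $\phi=e^{\beta|v|^2}-1$ and $y(t)=\int\phi f_t$. Since $\phi'+\phi_*'\le\phi+\phi_*+\phi\phi_*$, we have $\dot y\le Cy^2$. Moreover $y(0)\to0$ as $\beta\to0$. We can therefore choose $\beta>0$ so that $y\le1$ on $[0,T]$, and so that $g=e^{\beta|v|^2}f$ is initially bounded by a Gaussian. Then $\|g_t\|_1\le2$, and
\[
\partial_tg\le CQ^+_{\rm hs}(g,g),\qquad Q^+_{\rm hs}(g,g)=\iint|v-v_*|\,g'g_*'\,d\omega\,dv_* .
\]

We conclude with Carleman's argument \cite{Ca}. For a slab $\Sigma$ of thickness $\eta$, the set $\{\omega:v'\in\Sigma\}$ has area at most $4\pi\eta/|v-v_*|$. Hence $\int_\Sigma Q^+_{\rm hs}(g,g)\le4\pi\eta\|g\|_1^2$. It follows that the integral of $g_t$ over almost every plane is at most $C_T$. Averaging over the planes through $v$ gives $\int g_t(v')|v-v'|^{-1}dv'\le C_T$.

In Carleman's representation, $Q^+_{\rm hs}(g,g)(v)$ is a constant times $\int dv'\,g(v')|v-v'|^{-1}\int_{E_{vv'}}g$, where $E_{vv'}$ is the plane through $v$ orthogonal to $v-v'$. So $Q^+_{\rm hs}(g,g)\le C_T$, and $g$ is bounded on $[0,T]$.
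\end{proof}

\end{document}
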